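\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\dt}{\partial_t}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathfrak X}
\newcommand{\LL}{\mathbb L}
\newcommand{\Lh}{\widehat{\mathbb L}}
\newcommand{\kk}{\mathbf k}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rmk}{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Nonlinear Stability of Eddington's Standard Model\\ for Inviscid Radiational Gaseous Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
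We study spherically symmetric motions of an inviscid, self-gravitating gas which is surrounded by vacuum, heated at a uniform rate, and cooled by radiative diffusion with constant opacity. The steady states form Eddington's standard model of a star. We prove that they are nonlinearly stable if and only if the adiabatic exponent of the gas exceeds $4/3$. In that case, small compatible perturbations with the same mass generate global classical solutions, which keep the physical vacuum behaviour and converge exponentially to a steady state. The result holds for every mass, every radius and every share of radiation pressure. Radiation is the only source of dissipation.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Problems}

An inviscid star in which heat is carried by radiation is governed by the system
\begin{equation}\label{eq:euler}
\begin{cases}
\rho_t+\dv(\rho\vec u)=0 & \text{in }\Omega(t),\\
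(\rho\vec u)_t+\dv(\rho\vec u\otimes\vec u)+\nabla P+\rho\nabla\psi=0 & \text{in }\Omega(t),\\
(\rho e)_t+\dv(\rho e\vec u)+P\dv\vec u=\dv\bigl(\kappa\rho^{-1}\nabla\theta^4\bigr)+\epsilon\rho & \text{in }\Omega(t),\\
\Delta\psi=\rho & \text{in }\mathbb R^3.
\end{cases}
\end{equation}
Here $\rho,\vec u,\theta,\psi$ are the density, the velocity, the temperature and the gravitational potential, and $\Omega(t)=\{\rho>0\}$. The pressure and the specific internal energy are those of an ideal gas together with black body radiation,
\[
P=K\rho\theta+a\theta^4,\qquad e=c_\nu\theta+3a\theta^4/\rho,
\]
with constants $K,c_\nu>0$ and $a\ge0$. The adiabatic exponent of the gas is $1+K/c_\nu$. The constant $\epsilon>0$ is the rate at which energy is generated per unit mass. The heat flux, with a constant $\kappa>0$, is the radiative flux for constant opacity, as for electron scattering. The boundary moves with the gas, and
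\begin{equation}\label{eq:bc}
\rho=\theta=0\ \text{ on }\partial\Omega(t),\qquad \psi\to0\ \text{ at infinity}.
\end{equation}

The static spherical solutions were found by Eddington \cite{Ed26}; see also \cite{Ch}. They satisfy $P_r=-\rho\psi_r$ and $\kappa(\theta^4)_r=-\epsilon\rho\psi_r$, so $\kappa\theta^4=\epsilon P$. Hence
\[
K\rho\theta=\beta P,\qquad P=\tilde K\rho^{4/3},\qquad\text{where}\quad \beta:=1-\frac{a\epsilon}{\kappa},\quad \tilde K^3:=\frac{K^4\epsilon}{\kappa\beta^4}.
\]
They exist exactly when $\beta>0$, which is the Eddington limit, and we assume this throughout. Let $h$ be the Lane-Emden function of index three with unit radius,
\begin{equation}\label{eq:LE}
4\Bigl(h''+\frac2xh'\Bigr)+h^3=0,\qquad h'(0)=h(1)=0,\qquad h>0\text{ on }[0,1).
\end{equation}
It is even and analytic on $[-1,1]$, and $h'(1)<0$. The steady states are
\begin{equation}\label{eq:steady}
\rho_R(r)=\tilde K^{3/2}R^{-3}h^3(r/R),\qquad \theta_R(r)=\beta K^{-1}\tilde K^{3/2}R^{-1}h(r/R),\qquad R>0.
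\end{equation}
This is the \emph{standard model}. All radii have the same mass $M=16\pi|h'(1)|\tilde K^{3/2}$. This formula is Eddington's relation between the mass and the luminosity $\epsilon M$, and $M$ takes every positive value as $\epsilon$ varies. The squared sound speed vanishes linearly at the surface, so the surface is a physical vacuum boundary.

To serve as a model of a star, \eqref{eq:steady} has to be stable. This leads to three questions.
\begin{enumerate}
\item Does the leakage of heat damp every pulsation, or can the flux passing through the star drive some of them?
\item Can this damping, which degenerates at the surface, prevent the formation of singularities for all time without any viscosity?
\item For which values of the parameters is the star stable?
\end{enumerate}
We answer these questions for spherically symmetric motions. If $c_\nu<3K$, all pulsations are damped, and nearby solutions are global and converge exponentially to one of the states \eqref{eq:steady}. If $c_\nu\ge3K$, the star is nonlinearly unstable.

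There are two main difficulties. First, the star is not in thermodynamic equilibrium. Energy flows through it, so the energy and the entropy do not provide a Lyapunov functional, and the linearized problem is not self-adjoint. We have no small parameter with which to compare it to the adiabatic problem. Second, the sound waves obey a quasilinear hyperbolic equation. Both their speed and their damping rate vanish at the free boundary.

\subsection{Reviews of Related Works}

Our starting point is the work of Liu \cite{Liu}. It treats a uniformly heated star with the boundary condition \eqref{eq:bc}, with constant conductivity and without radiation pressure. Liu classified the steady states, proved local existence for viscous spherical motions, and found expanding and collapsing solutions when $c_\nu=3K$. Expanding viscous stars were studied further in \cite{Liu2}. The stability of the steady states and the inviscid initial value problem are not treated in \cite{Liu}. The conductivity $4\kappa\theta^3/\rho$ in \eqref{eq:euler} is constant on the states \eqref{eq:steady}, and for $a=0$ these are the profiles of \cite{Liu} with $\rho$ proportional to $\theta^3$. The two evolution problems are different, however, and we work with the radiative law.

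The damping of pulsations by the leakage of heat was first estimated by Eddington \cite{Ed18,Ed26}, who evaluated the heat exchange along an adiabatic oscillation. This quasi-adiabatic approximation fails near the surface, and the full linear problem is usually solved numerically \cite{Cox}. For other opacity laws and energy sources it does have growing oscillatory modes; see \cite{Cox,GG,GW}.

For the adiabatic Euler equations with a physical vacuum, local well-posedness is due to Coutand and Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM}. Makino \cite{Ma} constructed smooth radial motions near a Lane-Emden star on finite time intervals. The linear stability of adiabatic stars is studied in \cite{Lin,LZ,LWZ2}, and their nonlinear instability in \cite{Ja,CL}. The nonlinear stability theorems of Rein \cite{Re} and of Lin, Wang and Zhu \cite{LWZ} give orbital stability of weak solutions in an energy distance. They do not give regularity of the free boundary or convergence.

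The global regularity results known to us use expansion \cite{HJ}, friction \cite{LuZ}, or viscosity. In the viscous case, Luo, Xin and Zeng \cite{LXZ} proved the asymptotic stability of Lane-Emden stars under radial perturbations. Cheng, Lin and Wang extended it to general pressure laws \cite{CLW1} and to axisymmetric perturbations of slowly rotating stars \cite{CLW2}. These models are barotropic and the decay is algebraic. We know of no earlier theorem giving global classical solutions and asymptotic stability near a static inviscid star.

In the absence of vacuum and of a background heat flux, heat conduction is known to prevent small waves from breaking. This goes back to Slemrod's work on one-dimensional thermoelasticity \cite{Sl}. See \cite{RSZ,JMR} for exponential decay and for radial symmetry.

\subsection{Lagrangian Formulation, Methodology and Results}

Fix $R>0$ and put $\rho_*=\tilde K^{3/2}R^{-3}$. We measure length, density, time and pressure in the units $R$, $\rho_*$, $\rho_*^{-1/2}$ and $\rho_*^2R^2$. The reference star then has radius $1$ and density $h^3$. Its pressure and gravity are
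\[
w:=h^4,\qquad g:=-4h',\qquad\text{so that}\quad w_x=-h^3g,\quad (x^2g)_x=x^2h^3.
\]
Three parameters remain:
\[
\beta\in(0,1],\qquad n:=c_\nu/K>0,\qquad \Lambda:=4\epsilon\rho_*^{-3/2}R^{-2}>0.
\]

Consider a spherical motion of mass $M$. Let $r(t,x)$ be the radius of the shell which encloses the same mass as the shell of radius $x\in[0,1]$ in the reference star. Let $\Theta(t,x)$ be the ratio of the temperatures of these two shells, and set
\[
\eta=\frac rx,\qquad J=\frac{r^2r_x}{x^2},\qquad \Pi=\beta\frac\Theta J+(1-\beta)\Theta^4.
\]
Then $\rho=h^3/J$ and $P=w\Pi$. With the notation
\[
L_\eta f:=-x^{-2}\bigl(x^2\eta^4(hf_x-gf)\bigr)_x,
\]
the system \eqref{eq:euler} becomes
\begin{equation}\label{eq:lag}
\begin{cases}
r_{tt}+\eta^2(h\Pi_x-g\Pi)+g\eta^{-2}=0,\\[2pt]
w\bigl[(n\beta\Theta+3(1-\beta)\Theta^4J)_t+\Pi J_t\bigr]+\frac\Lambda4\bigl(L_\eta\Theta^4-h^3\bigr)=0.
\end{cases}
\end{equation}
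The condition \eqref{eq:bc} holds whenever $J$ and $\Theta$ are bounded above and below.

We take $U=(j,\tau):=(\ln J,\ln\Theta)$ as the unknown. The radius is recovered from
\begin{equation}\label{eq:eta}
\eta^3=\A J,\qquad \A f(x):=\frac3{x^3}\int_0^xf(y)y^2\,dy,\qquad x\eta_x=J\eta^{-2}-\eta.
\end{equation}
Applying $x^{-2}\partial_x(r^2\,\cdot\,)$ to the first equation of \eqref{eq:lag}, we arrive at
\begin{equation}\label{eq:F}
\F(U)=(\F_1(U),\F_2(U))=0,
\end{equation}
where
\[
\F_1(U):=J^{-1}\bigl[J_{tt}-2(3+x\partial_x)(\eta\eta_t^2)-L_\eta\Pi+h^3\bigr]
\]
and $\F_2(U)$ is the left side of the second equation of \eqref{eq:lag}. Integration from the centre leads back to \eqref{eq:lag}. The steady states \eqref{eq:steady} now form the line
\[
U=z\kk,\qquad \kk:=(3,-1),\qquad z\in\mathbb R,
\]
where $e^z$ is the radius.

The first ingredient of the proof is an exact identity for the linearized problem. For constant opacity, the pressure force and the heat flux are governed by the same operator $L:=L_1$. It is self-adjoint for the measure $wx^2dx$, and it is also accretive for the measure $x^2dx$. For an eigenvalue $\lambda$, we test the heat equation with a multiplier built from the resolvent of $L$ at a point proportional to $-|\lambda|^2$. The two properties of $L$ then exclude every nonzero $\lambda$ with $\re\lambda\ge0$, for all $\beta$ and $\Lambda$, as soon as $n<3$.

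The second ingredient removes the singular endpoints. The operator $L$ behaves like a radial Laplacian in three dimensions at the centre and in ten dimensions at the surface. The interpretation of the vacuum degeneracy through a higher dimensional Laplacian is due to Makino \cite{Ma}. We treat both ends at once by lifting \eqref{eq:F} to the sphere $\mathbb S^{12}$. There it becomes a nondegenerate wave equation coupled to a heat equation whose heat capacity vanishes on a submanifold.

The third ingredient is an estimate without loss of derivatives. We prove maximal regularity for the degenerate heat equation. It follows that, at high frequency, $j$ solves a wave equation with a damping term proportional to $wj_t$. A multiplier of Morawetz type shows that radial waves leave the surface, where this damping vanishes. A contraction argument on the whole time axis then yields the solution.

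Section \ref{sec:main} contains the theorems and some preliminaries. Section \ref{sec:spec} treats the eigenvalue problem, and Section \ref{sec:apriori} the a priori estimates. Stability is proved in Section \ref{sec:global} and instability in Section \ref{sec:inst}.

\section{Main Theorems and Preliminaries}\label{sec:main}

We write $A\lesssim B$ if $A\le CB$ with a constant independent of the functions involved, and $A\simeq B$ if also $B\lesssim A$. Constants may depend on $\beta,n,\Lambda$ and on the order of differentiation. Let
\[
S=\{(X,Y)\in\mathbb R^3\times\mathbb R^{10}:|X|^2+|Y|^2=1\},\qquad x=|X|.
\]
We identify functions of $x\in[0,1]$ with $O(3)\times O(10)$-invariant functions on $S$, and \emph{all function spaces below consist of such functions}. By Whitney's theorem on even functions, the smooth ones are exactly the smooth functions of $x^2\in[0,1]$. Examples are $h$, $g/x$, and the positive function $h/(1-x^2)$.

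In the round metric, the volume is a multiple of $x^2(1-x^2)^4dx$ and the squared gradient of $f$ is $(1-x^2)|f_x|^2$. Hence $S$ carries a smooth positive measure $\mu$ and a smooth conformal metric for which
\[
d\mu=x^2h^4dx,\qquad|\nabla f|^2=h|f_x|^2.
\]
The associated weighted Laplacian is $\Delta_Sf=x^{-2}h^{-4}(x^2h^5f_x)_x$. Let $H^l$ be the Sobolev space on $S$, with norm $\|\cdot\|_l$. We put $\|\cdot\|=\|\cdot\|_0$ and $\ip{f_1}{f_2}=\int f_1\bar f_2\,d\mu$. By \eqref{eq:LE} and \eqref{eq:eta},
\begin{equation}\label{eq:Leta}
L=-\Delta_S+h^3,\qquad L_\eta f=\eta^4Lf-\nabla\eta^4\cdot\nabla f+\frac{4g}x\,\eta(J-\eta^3)f.
\end{equation}

\begin{df}
For a time interval $I$ and an integer $s\ge1$, the space $\X^s(I)$ is defined by the norm
\[
\|U\|_{\X^s(I)}=\|j\|_{H^s(I\times S)}+\|L\tau\|_{H^{s-1}(I\times S)}+\|w\tau_t\|_{H^{s-1}(I\times S)}.
\]
A \emph{classical solution} is a solution of \eqref{eq:F} which belongs to $\X^{10}(I)$ for each compact $I$ in its interval of existence.
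\end{df}

Since $I\times S$ has dimension $13$, a classical solution has $j\in C^3$ and $\tau\in C^2$. It solves \eqref{eq:euler} and \eqref{eq:bc} pointwise.

\begin{df}\label{def:data}
The initial data $(j,j_t,\tau)|_{t=0}=(j_0,j_1,\tau_0)\in(H^{s+1})^3$ are \emph{compatible of order $s$} if there are $j_2,\dots,j_{s+1},\tau_1,\dots,\tau_s\in H^{s+1}$ such that
\[
U^\sharp:=\Bigl(\sum_{k=0}^{s+1}\frac{t^k}{k!}j_k,\ \sum_{k=0}^{s}\frac{t^k}{k!}\tau_k\Bigr)
\quad\text{satisfies}\quad \dt^k\F(U^\sharp)|_{t=0}=0\ \text{ for }k\le s-1.
\]
These functions are the initial time derivatives computed from the equations. We set
\[
\mathcal E_s^0:=\sum_{k=0}^{s+1}\|j_k\|_{s+1}+\sum_{k=0}^s\|\tau_k\|_{s+1}.
\]
\end{df}

The data of any sufficiently smooth solution are compatible. Lemma \ref{lm:data} shows that, for smooth data, compatibility can be achieved by adjusting finitely many derivatives of the temperature at the surface.

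\begin{thm}\label{thm:stable}
Let $c_\nu<3K$, and let $\beta\in(0,1]$ and $\Lambda>0$ be arbitrary. There is $\delta>0$, and for each integer $s\ge10$ there are $\varepsilon_0,C>0$, with the following property. If the initial data are compatible of order $s$ and $\mathcal E_s^0\le\varepsilon_0$, then \eqref{eq:F} has a unique classical solution on $0\le t<\infty$. Moreover, for some $z\in\mathbb R$,
\begin{equation}\label{eq:main}
|z|+\Bigl(\sum_{i=0}^\infty e^{2\delta i}\|U-z\kk\|^2_{\X^s([i,i+1])}\Bigr)^{1/2}\le C\mathcal E_s^0.
\end{equation}
\end{thm}

The Sobolev embedding and \eqref{eq:eta} translate this into the original variables.

\begin{cor}
The solution converges to the standard model $(\rho_\infty,\theta_\infty)$ of radius $e^z$. Uniformly for $0<x<1$,
\[
\Bigl|\frac{r(t,x)}{e^zx}-1\Bigr|+|r_t(t,x)|+\Bigl|\frac{\rho(t,r(t,x))}{\rho_\infty(e^zx)}-1\Bigr|+\Bigl|\frac{\theta(t,r(t,x))}{\theta_\infty(e^zx)}-1\Bigr|\lesssim e^{-\delta t}\mathcal E_s^0.
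\]
In particular, $\theta$ and $\rho^{1/3}$ are comparable to the distance to the surface, uniformly in time. The luminosity, which equals $\epsilon M(\eta\Theta)^4|_{x=1}$, converges exponentially to $\epsilon M$.
\end{cor}

The condition $c_\nu<3K$ is sharp.

\begin{thm}\label{thm:unstable}
Let $\beta\in(0,1]$, $\Lambda>0$ and $s\ge10$.
\begin{enumerate}
\item If $c_\nu>3K$, there are $\lambda_*>0$, a smooth pair $U_1$ with nonzero first component, and a classical solution on some interval $(-\infty,T]$ such that
\[
\|U-e^{\lambda_*t}U_1\|_{\X^s([t_0-1,t_0])}\lesssim e^{2\lambda_*t_0}\qquad\text{for }t_0\le T.
\]
\item If $c_\nu=3K$, then $U=\ln(1+vt)\,\kk$ is a solution for each $v\in\mathbb R$. For $v<0$ the star collapses at time $1/|v|$.
\end{enumerate}
In both cases there is $c_0>0$ such that some compatible data with arbitrarily small $\mathcal E_s^0$ lead to $\|j_t\|\ge c_0$ at a later time.
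\end{thm}

Here $j_t=\dv\vec u$. The solutions in the second part are the homologous motions of \cite{Liu}, which persist for \eqref{eq:euler}.

\begin{rmk}
The perturbations have the same mass as the steady state. This is necessary, because for given constants no spherical steady state has another mass. We make no claim about non-radial perturbations, other opacities or energy sources, or the constant conductivity used in \cite{Liu}.
\end{rmk}

We turn to the preliminaries. By \eqref{eq:Leta}, the derivative of $j\mapsto L_\eta1$ at $j=0$ is
\[
Bj:=\frac43h^3\A j+\frac{4g}x(j-\A j)=\frac43x^{-2}(x^2g\A j)_x.
\]

\begin{lm}\label{lm:ops}
\begin{enumerate}
\item[a)] $\A$ and $B$ are bounded on $H^l$ for every integer $l\ge0$.
\item[b)] $L$ is self-adjoint, $\ip{Lf}f\simeq\|f\|_1^2$, and $L:H^{l+2}\to H^l$ is an isomorphism. The operator $L^{-1}$ is of trace class on $H^0$, and for smooth $f$,
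\begin{equation}\label{eq:Linv}
L^{-1}f=\frac1{3w}\int_x^1yh^3\A f\,dy.
\end{equation}
\item[c)] $\|h^{-1/2}f\|\lesssim\|f\|_1$.
\end{enumerate}
\end{lm}

\begin{proof}
a) On $\{x<1/2\}$ the norms are those of radial functions of $X\in\mathbb R^3$, and $\A f(X)=3\int_0^1f(yX)y^2dy$. The $H^l$ norm of $f(y\,\cdot)$ on this ball is at most $Cy^{-3/2}\|f\|_l$, so Minkowski's inequality applies. On $\{x>1/4\}$, the Cauchy inequality gives $|\A f|\lesssim h^{-3/2}\|f\|$, which is the bound for $l=0$. There $x$ is smooth on $S$ and $\nabla\A f=3(f-\A f)\nabla x/x$. The other bounds follow by induction.

b) The first assertions are standard, since $S$ is compact and connected and $h^3\ge0$ does not vanish identically. On invariant functions, minus the round Laplacian has the simple eigenvalues $2k(2k+11)$, $k\ge0$. By the min-max principle the eigenvalues of $L$ grow like $k^2$, so $L^{-1}$ is of trace class. To get \eqref{eq:Linv}, integrate $L\phi=-x^{-2}(x^2h^{-3}(w\phi)_x)_x=f$ twice.

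c) This is Hardy's inequality $\int_0^1y^3f^2dy\lesssim\int_0^1y^5(f^2+f_y^2)dy$, applied near $y=1-x=0$.
\end{proof}

Define the constants
\begin{equation}\label{eq:bcd}
b=4-3\beta>0,\qquad c=n\beta+12(1-\beta)>0,\qquad d=b-\frac c3=\beta\Bigl(1-\frac n3\Bigr).
\end{equation}
For a coefficient $q=q(t,x)$, let
\begin{equation}\label{eq:LL}
\LL_qU:=\begin{pmatrix}j_{tt}-q\Delta_Sj+\beta h^3j-Bj-bL\tau\\[2pt] w(c\tau_t+bj_t)+\Lambda L\tau+\frac\Lambda4Bj\end{pmatrix}.
\end{equation}
To first order $\Pi=1-\beta j+b\tau$, so $\LL:=\LL_\beta$ is the linearization of $\F$ at zero. We define $\N$ by
\begin{equation}\label{eq:split}
\F(U)=\LL_{q(U)}U-\N(U),\qquad q(U):=\beta\eta^4e^{\tau-2j}.
\end{equation}
We also write $\mathcal DU=(j,j_t,\nabla j,\tau,\nabla\tau,\Delta_S\tau,w\tau_t,\eta-1,\eta_t,\nabla\eta)$.

\begin{lm}\label{lm:N}
Let $s\ge9$ and let $I$ be a unit interval. The maps $q$ and $\N$ are smooth from a neighbourhood of zero in $\X^s(I)$ into $H^{s-1}(I\times S)$, and
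\[
q(0)=\beta,\qquad\N'(0)=0,\qquad\N(z\kk)=0.
\]
If $|\mathcal DU|,|\mathcal D\tilde U|\le\varrho$ with $\varrho$ small, then at each time
\begin{multline}\label{eq:Nlow}
\|\N(U)-\N(\tilde U)\|+\varrho\|q(U)-q(\tilde U)\|\\
\lesssim\varrho\bigl(\|j-\tilde j\|_1+\|j_t-\tilde j_t\|+\|\tau-\tilde\tau\|_2+\|w(\tau_t-\tilde\tau_t)\|\bigr).
\end{multline}
\end{lm}

\begin{proof}
Expand $\F$ by \eqref{eq:Leta}, and eliminate $x\eta_x$ and $x\eta_{xt}$ by \eqref{eq:eta}. Second derivatives of $j$ occur only in the expression $j_{tt}-q(U)\Delta_Sj$ in $\F_1$. All other terms are analytic functions of $\mathcal DU$ with smooth coefficients on $S$. Their linear part involves $\eta-1$, but not $\eta_t$ or $\nabla\eta$. Hence $\N(U)$ is the sum of such a function vanishing to second order and a smooth multiple of $\eta-1-\frac13\A j$. The latter is of second order in $j$.

The space $H^{s-1}(I\times S)$ is an algebra. By Lemma \ref{lm:ops}, $U\mapsto\mathcal DU$ is a smooth map into it. This proves the smoothness and $\N'(0)=0$. Both $\F$ and every $\LL_q$ vanish at $z\kk$, so $\N(z\kk)=0$. Finally, \eqref{eq:Nlow} follows from the mean value theorem and the boundedness of $\A$ on $H^0$ and $H^1$.
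\end{proof}

The last lemma of this section shows that the density and the velocity may be perturbed arbitrarily.

\begin{lm}\label{lm:data}
Let $j_0,j_1,\tilde\tau_0$ be smooth. There is a polynomial $p$ with $p(0)=0$ such that the data $(j_0,j_1,\tilde\tau_0+p(1-x^2))$ are compatible of order $s$. It can be chosen so that $\mathcal E_s^0\to0$ as $(j_0,j_1,\tilde\tau_0)\to0$ in $C^\infty$.
\end{lm}

\begin{proof}
The only obstacle in computing the initial time derivatives is the division by $w$ at $y=1-x=0$. We first solve \eqref{eq:lag} by formal series $r=\sum r_{k,l}t^ky^l$ and $\Theta=\sum\Theta_{k,l}t^ky^l$. The coefficients $r_{0,l}$ and $r_{1,l}$ are given by the data, and we prescribe $\Theta|_{y=0}\equiv e^{\tilde\tau_0(1)}$. Order the coefficients by $k+2l$, then by $k$, and put $r_{k,l}$ before $\Theta_{k,l}$.

Since $h\partial_x$ does not lower the degree in $y$, the coefficient of $t^ky^l$ in the first equation expresses $r_{k+2,l}$ through earlier coefficients. In the second equation, $\Theta_{k,l+1}$ appears multiplied by a nonzero multiple of $(l+1)(l+5)$. Since $w=O(y^4)$, all other coefficients that appear are earlier. The formal solution therefore exists.

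Choose $p$ so that the initial temperature agrees with the formal one to a high order, depending only on $s$. By induction, each of the finitely many time derivatives in Definition \ref{def:data} is smooth and agrees with the formal one to high order. Indeed, the function to be divided by $w$ agrees to high order with $w$ times a formal series. All these operations are continuous in $C^\infty$, and zero data give zero.
\end{proof}

\section{The Spectrum of the Steady States}\label{sec:spec}

Let $\Lh(\lambda):(H^2)^2\to(H^0)^2$ be the operator obtained from $\LL$ by replacing $\dt$ with $\lambda\in\mathbb C$. It differs from the isomorphism
\[
\mathbb P(j,\tau):=(\beta Lj-bL\tau,\ \Lambda L\tau)
\]
by an operator which is bounded on $(H^0)^2$. Hence it is Fredholm of index zero, and its kernel consists of smooth functions. We call $\lambda$ an \emph{eigenvalue} if the kernel is nontrivial. Set
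\[
Q:=1-\tfrac34L^{-1}B,\qquad\sigma:=\tau+\tfrac14L^{-1}Bj=\tau+\tfrac13(j-Qj).
\]
The variable $\sigma$ vanishes exactly when the luminosity is unperturbed, as in the strongly non-adiabatic approximation of \cite{GG}. Using \eqref{eq:bcd}, we find
\begin{equation}\label{eq:symbol}
\Lh(\lambda)U=\bigl(\lambda^2j+L(\beta Qj-b\sigma),\ \ \lambda w\xi+\Lambda L\sigma\bigr),
\end{equation}
where
\begin{equation}\label{eq:xi}
\xi:=c\tau+bj=c\sigma+dj+\tfrac c3Qj
\end{equation}
is proportional to the perturbation of the entropy.

\subsection{Non-Existence of Undamped Pulsations}

\begin{lm}\label{lm:ident}
For smooth complex functions,
\begin{gather}
\ip{Qf_1}{f_2}=\ip{f_1-\A f_1}{f_2-\A f_2},\label{eq:Q}\\
\re\int_0^1(Lf)\bar f\,x^2dx=\int_0^1\Bigl(h|f_x|^2+\frac12h^3|f|^2\Bigr)x^2dx+\frac12g(1)|f(1)|^2.\label{eq:accr}
\end{gather}
In particular, $Q$ is self-adjoint and nonnegative, and its kernel consists of the constants.
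\end{lm}

\begin{proof}
Since $\A Bf=4g\A f/x$, formula \eqref{eq:Linv} gives $(wL^{-1}Bf_1)_x=\frac43w_x\A f_1$. Also $x^2f_2=\frac13(x^3\A f_2)_x$. Two integrations by parts yield
\[
\tfrac34\ip{L^{-1}Bf_1}{f_2}=\frac13\int_0^1w\,\bigl(x^3\A f_1\,\overline{\A f_2}\bigr)_x\,dx
=\ip{f_1}{\A f_2}+\ip{\A f_1}{f_2}-\ip{\A f_1}{\A f_2}.
\]
This is \eqref{eq:Q}. The statement about the kernel follows from $x(\A f)_x=3(f-\A f)$. Next,
\[
\int_0^1(Lf)\bar fx^2dx=g(1)|f(1)|^2+\int_0^1h|f_x|^2x^2dx-\int_0^1x^2gf\bar f_x\,dx.
\]
Take real parts and integrate the last term by parts, using $(x^2g)_x=x^2h^3$.
\end{proof}

\begin{prop}\label{prop:modes}
If $n<3$, there is no eigenvalue $\lambda\ne0$ with $\re\lambda\ge0$.
\end{prop}

\begin{proof}
Here $d>0$. Let $\Lh(\lambda)U=0$ for such a $\lambda$. By \eqref{eq:symbol},
\begin{equation}\label{eq:eig}
b\sigma=\beta Qj+\lambda^2L^{-1}j,\qquad\lambda w\xi+\Lambda L\sigma=0.
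\end{equation}
Put $\omega=c/(3\beta)$ and
\[
Z:=d+\omega|\lambda|^2L^{-1},\qquad\phi:=Z^{-1}\sigma=(dL+\omega|\lambda|^2)^{-1}L\sigma.
\]
The operator $Z$ is self-adjoint and positive, and $\phi$ is smooth. Multiply the second equation in \eqref{eq:eig} by $x^2\bar\phi$ and integrate with respect to $dx$. Since $L\sigma=dL\phi+\omega|\lambda|^2\phi$, the identity \eqref{eq:accr} gives
\begin{equation}\label{eq:key}
\re\bigl(\lambda\ip\xi\phi\bigr)+\Lambda\omega|\lambda|^2\int_0^1|\phi|^2x^2dx\le0.
\end{equation}

We claim that the first term is nonnegative. Eliminate $Qj$ from \eqref{eq:xi} by the first equation in \eqref{eq:eig}. This gives
\[
\xi=(c+b\omega)\sigma+Zj-\omega(\lambda^2+|\lambda|^2)L^{-1}j.
\]
We have $\lambda(\lambda^2+|\lambda|^2)=2\lambda^2\re\lambda$ and $\ip{Zj}\phi=\ip j\sigma$. By \eqref{eq:eig} again,
\[
b\re\bigl(\lambda\ip j\sigma\bigr)=(\re\lambda)\bigl(\beta\ip{Qj}j+|\lambda|^2\ip{L^{-1}j}j\bigr).
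\]
Therefore $\re(\lambda\ip\xi\phi)$ equals $\re\lambda$ times
\[
(c+b\omega)\ip{Z\phi}\phi+\frac\beta b\ip{Qj}j+\frac{|\lambda|^2}b\ip{L^{-1}j}j-2\omega\re\bigl(\lambda^2\ip{L^{-1}j}\phi\bigr).
\]
Let $p_1=|\lambda|\|L^{-1/2}\phi\|$ and $p_2=|\lambda|\|L^{-1/2}j\|$. Since $Q\ge0$ and $\ip{Z\phi}\phi\ge\omega p_1^2$, the last display is at least
\[
b\omega^2p_1^2+b^{-1}p_2^2-2\omega p_1p_2=b^{-1}(b\omega p_1-p_2)^2\ge0.
\]
This proves the claim.

Now \eqref{eq:key} forces $\phi=0$. Hence $\sigma=0$, and $\xi=0$ by \eqref{eq:eig}. Then \eqref{eq:xi} reads $dj+\frac c3Qj=0$, so $j=0$ and $\tau=0$.
\end{proof}

\subsection{The Homology Mode}

By \eqref{eq:symbol} and Lemma \ref{lm:ident}, the kernel of $\Lh(0)$ is spanned by $\kk$. Its range is annihilated by the functional
\[
\ell(F,G):=\ip{\Lambda F+bG}{L^{-1}1}.
\]
Since $\Lh'(0)\kk=(0,3dw)$ and $L^{-1}1>0$ by \eqref{eq:Linv},
\[
\ell\bigl(\Lh'(0)\kk\bigr)=c_*d,\qquad c_*:=3b\ip w{L^{-1}1}>0.
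\]
Neither $\Lh(0)$, $\ell$ nor $c_*$ depends on $n$. Fix a real $\Phi_0$ with $\ell(\Phi_0)=1$ and a real bounded functional $\pi$ on $(H^0)^2$ with $\pi(\kk)=1$. Set $\mathbb M(\lambda)=\Lh(\lambda)+\Phi_0\pi$.

\begin{lm}\label{lm:zero}
For $\lambda$ near zero, $\mathbb M(\lambda)$ is invertible, and
\begin{equation}\label{eq:zeta}
\zeta(\lambda):=1-\pi\mathbb M(\lambda)^{-1}\Phi_0=c_*d\,\lambda+O(\lambda^2).
\end{equation}
If $n\ne3$, then $\Lh(\lambda)^{-1}$ has a simple pole at zero with residue $\kk\ell/(c_*d)$.
\end{lm}

\begin{proof}
We have $\ell\,\mathbb M(0)=\pi$ and $\mathbb M(0)\kk=\Phi_0$. If $\mathbb M(0)U=0$, then $\pi U=0$ and $\Lh(0)U=0$, so $U=0$. Thus $\mathbb M(0)$ is invertible. The same two relations give $\zeta(0)=0$ and $\zeta'(0)=\ell(\Lh'(0)\kk)$. The last assertion follows from
\[
\Lh^{-1}=\mathbb M^{-1}+\zeta^{-1}\,\mathbb M^{-1}\Phi_0\,\pi\,\mathbb M^{-1}.\qedhere
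\]
\end{proof}

\section{A Priori Estimates}\label{sec:apriori}

In this section $n>0$ is arbitrary. For $\gamma\in\mathbb R$ and functions on $(-\infty,T)\times S$, let
\[
\|u\|_{H^s_\gamma}^2=\sum_{k+l\le s}\int_{-\infty}^Te^{-2\gamma t}\|\dt^ku\|_l^2\,dt.
\]
The spaces $L^2_\gamma H^l$, $L^2_\gamma=H^0_\gamma$ and $\X^s_\gamma$ are defined with the same weight. For fixed $\gamma$, these norms are equivalent to weighted $\ell^2$ sums of the norms on unit intervals. All constants below are independent of $T$ and locally uniform in $n$. They may depend on $\gamma$ unless we say otherwise. The number $\delta_0\in(0,\beta/2)$ is a small constant, fixed in Lemmas \ref{lm:res} and \ref{lm:wave}.

We use a standard consequence of the theorems of Plancherel and Paley-Wiener. Let $\mathcal R(\lambda)$ be a bounded holomorphic family of operators between Hilbert spaces, for $\re\lambda\ge\gamma$. Then the Laplace multiplier $\mathcal R(\dt)$ is bounded on $e^{\gamma t}L^2(\mathbb R)$ by $\sup\|\mathcal R\|$. It is also \emph{causal}: its output for $t<T$ depends only on its input for $t<T$. So it acts on functions on $(-\infty,T)$ with the same bound. If $\mathcal R$ inverts the symbol of an equation with time-independent coefficients, then $\mathcal R(\dt)$ represents the solutions on $(-\infty,T)$, as one sees by extending them beyond $T$.

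\subsection{Elliptic Estimates}

We begin with the heat operator $\mathcal H:=cw\dt+\Lambda L$.

\begin{lm}\label{lm:res}
If $\delta_0$ is small and $\re\lambda\ge-\delta_0$, the equation $\lambda cwu+\Lambda Lu=G$ is uniquely solvable, and
\begin{align}
|\lambda|^{1/2}\|h^2u\|+\|u\|_1&\lesssim\|G\|_{-1},\label{eq:res1}\\
|\lambda|\|wu\|+\|u\|_2&\lesssim\|G\|.\label{eq:res2}
\end{align}
\end{lm}

\begin{proof}
Test the equation with $u$ and take real and imaginary parts. For small $\delta_0$,
\[
\mathcal I:=|\lambda|\|h^2u\|^2+\|u\|_1^2\lesssim|\ip Gu|.
\]
This gives the solvability and \eqref{eq:res1}. It also gives \eqref{eq:res2} for $|\lambda|\le1$, so let $|\lambda|\ge1$. By H\"older's inequality and Lemma \ref{lm:ops} c),
\begin{align*}
\|u\|^2&\le\|h^{-1/2}u\|^{8/5}\|h^2u\|^{2/5}\lesssim|\lambda|^{-1/5}\mathcal I,\\
\|h^{3/2}u\|^2&\le\|h^{-1/2}u\|^{2/5}\|h^2u\|^{8/5}\lesssim|\lambda|^{-4/5}\mathcal I.
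\end{align*}
The first line and $\mathcal I\lesssim\|G\|\|u\|$ imply $\mathcal I\lesssim|\lambda|^{-1/5}\|G\|^2$. The second line then gives $\|h^{3/2}u\|^2\lesssim|\lambda|^{-1}\|G\|^2$.

Now test the equation with $wu$. Since $|\nabla w|\lesssim h^{7/2}$, the real and imaginary parts give
\[
|\lambda|\|wu\|^2+\|h^2\nabla u\|^2\lesssim\|G\|\|wu\|+\|h^{3/2}u\|\|h^2\nabla u\|+\|h^{3/2}u\|^2.
\]
Hence $|\lambda|\|wu\|^2\lesssim|\lambda|^{-1}\|G\|^2$. The equation then bounds $Lu$.
\end{proof}

\begin{lm}\label{lm:heat}
Let $\gamma\ge-\delta_0$, $s\ge1$ and $G\in H^{s-1}_\gamma$. The equation $\mathcal H\tau=G$ has a unique solution with $L\tau,w\tau_t\in L^2_\gamma$, and
\begin{equation}\label{eq:heat}
\|L\tau\|_{H^{s-1}_\gamma}+\|w\tau_t\|_{H^{s-1}_\gamma}\lesssim\|G\|_{H^{s-1}_\gamma},
\end{equation}
with a constant independent of $\gamma$. If instead $\mathcal H\tau=G-bwj_t$ with $j\in H^2_\gamma$, then for every $\vartheta>0$,
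\begin{equation}\label{eq:couple}
\|w\tau_t\|_{L^2_\gamma}\le C\|G\|_{L^2_\gamma}+\vartheta\bigl(\|j_{tt}\|_{L^2_\gamma H^{-1}}+\|j\|_{H^1_\gamma}\bigr)+C_\vartheta\|j\|_{L^2_\gamma}.
\end{equation}
\end{lm}

\begin{proof}
By \eqref{eq:res2} and causality, the solution exists, is unique, and satisfies $\|L\dt^k\tau\|_{L^2_\gamma}\lesssim\|\dt^kG\|_{L^2_\gamma}$. For $l\ge1$ and $k+l\le s-1$, the equation gives
\[
\|L\dt^k\tau\|_l\lesssim\|\dt^kG\|_l+\|L\dt^{k+1}\tau\|_{l-1}.
\]
Induction on $l$ bounds $L\tau$, and the equation bounds $w\tau_t$. This proves \eqref{eq:heat}.

For \eqref{eq:couple} we may take $G=0$ by linearity. Extend $j$ beyond $T$ by a $C^1$ reflection and a cut-off. This increases the two norms of $j$ in \eqref{eq:couple} by at most a constant factor, and by causality it does not change $\tau$ for $t<T$. On the line $\re\lambda=\gamma$, the estimate \eqref{eq:res1} gives
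\[
\|\lambda w\hat\tau\|\lesssim|\lambda|^{3/2}\|\hat j\|_{-1}\le(\vartheta|\lambda|^2+C_\vartheta)\|\hat j\|_{-1}.
\]
Plancherel's theorem completes the proof.
\end{proof}

\subsection{Energy Estimates}

Put $\nu=b^2/\Lambda$. The next lemma shows that a damping which vanishes at the surface is sufficient.

\begin{lm}\label{lm:wave}
If $\delta_0$ is small, $\|q-\beta\|_{W^{1,\infty}}\le\delta_0$ and $\gamma\ge-\delta_0$, then every $j\in H^2_\gamma$ satisfies
\[
\|j\|_{H^1_\gamma}\lesssim\|j_{tt}-q\Delta_Sj+\nu wj_t\|_{L^2_\gamma}+\|j\|_{L^2_\gamma}.
\]
\end{lm}

\begin{proof}
By density we may assume that $j$ is real and smooth and vanishes for very negative $t$. Let $F=j_{tt}-q\Delta_Sj+\nu wj_t$, and set
\[
E=\frac12\int\bigl(j_t^2+q|\nabla j|^2+j^2\bigr)d\mu,\qquad\mathcal K=\delta_0E+(\|F\|+\|j\|)E^{1/2}.
\]
The multiplier $j_t$ gives
\begin{equation}\label{eq:en}
E'+\nu\int wj_t^2\,d\mu\le C\mathcal K.
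\end{equation}
Next let $k_0=-h'(1)/2>0$ and
\[
\mathcal Mj=2xhj_x+(h+4xh'-k_0)j,\qquad E_1=\int j_t\,\mathcal Mj\,d\mu.
\]
Since $|hj_x|\lesssim|\nabla j|$, we have $\|\mathcal Mj\|^2+|E_1|\lesssim E$. Integration by parts, in which all boundary terms vanish, shows that
\begin{align*}
\int2xhj_{xt}j_t\,d\mu&=-\int(3h+5xh')j_t^2\,d\mu,\\
\int2xhj_x\,q\Delta_Sj\,d\mu&=\int_0^1\frac q{xh^4}\bigl((x^2h^5j_x)^2\bigr)_x\,dx=\int\bigl(q(h+4xh')-xhq_x\bigr)|\nabla j|^2d\mu.
\end{align*}
Consequently,
\[
E_1'=\int(-2h-xh'-k_0)j_t^2\,d\mu+k_0\int q|\nabla j|^2d\mu-\nu\int wj_t\,\mathcal Mj\,d\mu+O(\mathcal K).
\]
The coefficient of $j_t^2$ equals $k_0$ at $x=1$, so it is at least $k_0/2-Cw$ on $[0,1]$. By the Cauchy inequality,
\begin{equation}\label{eq:mor}
E_1'\ge\frac{k_0}2E-C\int wj_t^2\,d\mu-C\mathcal K.
\end{equation}

The constants so far do not depend on $\delta_0$. For a small fixed $k_1>0$, the function $\tilde E=E-k_1E_1$ is comparable to $E$. By \eqref{eq:en} and \eqref{eq:mor}, it satisfies $\tilde E'+\frac12k_0k_1E\le C\mathcal K$. For small $\delta_0$ this implies
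\[
\tilde E'+4\delta_0\tilde E\lesssim\|F\|^2+\|j\|^2.
\]
Multiply by $e^{-2\gamma t}$ and integrate.
\end{proof}

\begin{prop}\label{prop:basic}
Let $\|q-\beta\|_{W^{1,\infty}}\le\delta_0$ and $\gamma\ge-\delta_0$. If $U\in\X^1_\gamma$ and $j\in H^2_\gamma$, then
\begin{equation}\label{eq:basic}
\|U\|_{\X^1_\gamma}\lesssim\|\LL_qU\|_{L^2_\gamma}+\|j\|_{L^2_\gamma}.
\end{equation}
There is $\gamma_0>0$ such that the last term may be omitted when $\gamma\ge\gamma_0$.
\end{prop}

\begin{proof}
Let $\LL_qU=(F,G)$, and denote the right side of \eqref{eq:basic} by $\mathcal K$. Eliminating $L\tau$ between the two equations, we get
\[
j_{tt}-q\Delta_Sj+\nu wj_t=F+\frac b\Lambda G+\Bigl(1-\frac b4\Bigr)Bj-\beta h^3j-\frac{bc}\Lambda w\tau_t.
\]
Lemma \ref{lm:wave}, and then this equation itself, yield
\[
\|j\|_{H^1_\gamma}+\|j_{tt}\|_{L^2_\gamma H^{-1}}\lesssim\mathcal K+\|w\tau_t\|_{L^2_\gamma}.
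\]
Since $\mathcal H\tau=G-\frac\Lambda4Bj-bwj_t$, the estimate \eqref{eq:couple} with small $\vartheta$ absorbs the last term. Then \eqref{eq:heat} bounds $L\tau$ and $w\tau_t$, which proves \eqref{eq:basic}.

For large $\gamma$, the usual energy inequality and \eqref{eq:heat} give
\[
\gamma\|j\|_{H^1_\gamma}\lesssim\|j_{tt}-q\Delta_Sj\|_{L^2_\gamma}\lesssim\|\LL_qU\|_{L^2_\gamma}+\|j\|_{H^1_\gamma},
\]
with constants independent of $\gamma$. This proves the last assertion.
\end{proof}

\subsection{Higher Regularity}

Let $[q]_s$ be the supremum of $\|q-\beta\|_{H^s(I\times S)}$ over the unit intervals $I\subset(-\infty,T)$. For $s\ge8$ it controls $\|q-\beta\|_{W^{1,\infty}}$.

\begin{lm}\label{lm:high}
Let $s\ge9$ and $\gamma\ge-\delta_0$. If $[q]_{s-1}$ is small, depending on $s$ and $\gamma$, then every $U\in\X^{s+1}_\gamma$ satisfies
\[
\|U\|_{\X^s_\gamma}\lesssim\|\LL_qU\|_{H^{s-1}_\gamma}+\|j\|_{L^2_\gamma}.
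\]
\end{lm}

\begin{proof}
Let $\LL_qU=(F,G)$ and
\[
\mathcal K=\|(F,G)\|_{H^{s-1}_\gamma}+[q]_{s-1}\|j\|_{H^s_\gamma}+\|j\|_{H^{s-1}_\gamma}.
\]
For $k\le s-1$ we have $\LL_q\dt^kU=\dt^k(F,G)+([\dt^k,q]\Delta_Sj,0)$. The commutator is a sum of products of derivatives of $q_t$ and of $\Delta_Sj$, of total order at most $s-2$. As $s-2>13/2$, its $L^2$ norm on a unit interval is at most $C\|q_t\|_{H^{s-2}}\|\Delta_Sj\|_{H^{s-2}}$. Proposition \ref{prop:basic} therefore gives
\[
\sum_{k\le s-1}\|\dt^kj\|_{H^1_\gamma}\lesssim\mathcal K.
\]

To recover the spatial derivatives, write the first equation as
\[
\beta Lj+j_{tt}=F+(q-\beta)\Delta_Sj+Bj+bL\tau.
\]
By \eqref{eq:heat} with $s-1$ in place of $s$, the right side is bounded by $C\mathcal K$ in $H^{s-2}_\gamma$. Hence
\[
\|\dt^kj\|_{L^2_\gamma H^{l+2}}\lesssim\|\dt^{k+2}j\|_{L^2_\gamma H^l}+\mathcal K\qquad\text{for }k+l\le s-2.
\]
Induction on $l$ yields $\|j\|_{H^s_\gamma}\lesssim\mathcal K$. We absorb the second term of $\mathcal K$ by smallness, and interpolate the third between $H^s_\gamma$ and $L^2_\gamma$. Finally, \eqref{eq:heat} bounds $\tau$.
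\end{proof}

\section{Global Well-posedness of \eqref{eq:F}}\label{sec:global}

\subsection{The Linearized Problem}

\begin{lm}\label{lm:gap}
There is $\lambda_0$, locally uniform in $n>0$, such that $\Lh(\lambda)^{-1}$ exists and is uniformly bounded on $(H^0)^2$ for $\re\lambda>-\delta_0$ and $|\lambda|\ge\lambda_0$. If $n<3$, there is $\delta\in(0,\delta_0)$ such that
\begin{equation}\label{eq:laurent}
\Lh(\lambda)^{-1}=\lambda^{-1}\kk\ell_1+\mathcal R(\lambda),\qquad\ell_1:=\ell/(c_*d),
\end{equation}
where $\mathcal R$ is bounded and holomorphic for $\re\lambda\ge-\delta$.
\end{lm}

\begin{proof}
Apply \eqref{eq:basic} with $q=\beta$, $\gamma=-\delta_0$ and $T=0$ to the function $e^{\lambda t}U(x)$. The time integral is the same in all terms and cancels. This leaves
\[
|\lambda|\|j\|+\|j\|_1+\|\tau\|_2\lesssim\|\Lh(\lambda)U\|+\|j\|.
\]
For large $|\lambda|$ the last term is absorbed. Since the index is zero, the first assertion follows.

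By the analytic Fredholm theorem, there are then only finitely many eigenvalues with $\re\lambda\ge-\delta_0/2$. If $n<3$, Proposition \ref{prop:modes} lets us choose $\delta$ so that zero is the only one with $\re\lambda\ge-\delta$. Lemma \ref{lm:zero} gives \eqref{eq:laurent}.
\end{proof}

Fix a smooth function $\chi(t)$ which is $0$ for $t\le-1$ and $1$ for $t\ge-1/2$. When $n<3$, let $\mathfrak Y^s$ be the space of functions on $\mathbb R\times S$ of the form
\[
U=z\chi\kk+V,\qquad V=0\ \text{ for }t\le-1,\qquad\|U\|_{\mathfrak Y^s}:=|z|+\|V\|_{\X^s_{-\delta}}<\infty,
\]
where the last norm is taken with $T=\infty$.

\begin{prop}\label{prop:lin}
Let $s\ge9$.
\begin{enumerate}
\item[a)] Let $n>0$, $\gamma\ge\gamma_0$ and $T<\infty$. If $[q]_{s-1}$ is small, then for each $\Phi\in H^{s-1}_\gamma$ the equation $\LL_qU=\Phi$ has a unique solution in $\X^s_\gamma$, and $\|U\|_{\X^s_\gamma}\lesssim\|\Phi\|_{H^{s-1}_\gamma}$. The smallness and the constant do not depend on $T$.
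\item[b)] Let $n<3$ and $T=\infty$. If $[q]_{s-1}$ is small and $\Phi\in H^{s-1}_{-\delta}$ vanishes for $t\le-1$, then $\LL_qU=\Phi$ has a unique solution in $\mathfrak Y^s$, and $\|U\|_{\mathfrak Y^s}\lesssim\|\Phi\|_{H^{s-1}_{-\delta}}$.
\end{enumerate}
\end{prop}

\begin{proof}
In both cases, uniqueness follows from the last assertion of Proposition \ref{prop:basic}. By mollification, cut-off and weak compactness, it suffices to prove existence and the bounds when $q$ and $\Phi=(F,G)$ are smooth and $\Phi$ vanishes for $t\le t_0$. In case b) we keep $t_0=-1$.

\emph{Smooth solutions.} Fix $T<\infty$ and $k\ge2$. Given $\tilde j\in H^k_{\gamma'}$ vanishing for $t\le t_0$, solve successively
\[
\mathcal H\tau=G-bw\tilde j_t-\tfrac\Lambda4B\tilde j,\qquad j_{tt}-q\Delta_Sj=F+bL\tau+(B-\beta h^3)\tilde j,
\]
with $\tau=j=0$ for $t\le t_0$. The second problem is a wave equation with smooth coefficients on a compact manifold. For large $\gamma'$, its solution operator from $H^{k-1}_{\gamma'}$ to $H^k_{\gamma'}$ has norm $O(1/\gamma')$. The constant in \eqref{eq:heat} is independent of $\gamma'$, so $\tilde j\mapsto j$ is a contraction for large $\gamma'$. Since $k$ and $T$ are arbitrary, we obtain a smooth solution which vanishes for $t\le t_0$.

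\emph{Proof of a).} Combine Lemma \ref{lm:high} with the last assertion of Proposition \ref{prop:basic}.

\emph{Proof of b).} Fix $0<T<\infty$ and take all norms on $(-\infty,T)$. We have
\[
\LL U=\Psi:=\Phi+((q-\beta)\Delta_Sj,0).
\]
By \eqref{eq:laurent} and causality,
\[
U(t)=\kk\int_{-1}^t\ell_1(\Psi)\,dt'+\mathcal R(\dt)\Psi\qquad\text{for }t<T.
\]
Set $z_T=\int_{-1}^T\ell_1(\Psi)\,dt$ and $V=U-z_T\chi\kk$. Then $V=0$ for $t\le-1$, and
\[
V=\kk\Bigl((1-\chi)z_T-\int_t^T\ell_1(\Psi)\,dt'\Bigr)+\mathcal R(\dt)\Psi.
\]
The functions $U$ and $V$ have the same spatial derivatives. The inequalities of Cauchy and Young therefore give
\[
|z_T|+\|V\|_{L^2_{-\delta}}\lesssim\|\Psi\|_{L^2_{-\delta}}\lesssim\|\Phi\|_{L^2_{-\delta}}+[q]_{s-1}\|V\|_{\X^s_{-\delta}}.
\]
On the other hand, $\LL_qV=\Phi-z_T\LL(\chi\kk)$, where $\LL(\chi\kk)$ is smooth and has compact support. By Lemma \ref{lm:high},
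\[
\|V\|_{\X^s_{-\delta}}\lesssim\|\Phi\|_{H^{s-1}_{-\delta}}+|z_T|+\|V\|_{L^2_{-\delta}}.
\]
For small $[q]_{s-1}$, these two estimates bound $|z_T|+\|V\|_{\X^s_{-\delta}}$ by $C\|\Phi\|_{H^{s-1}_{-\delta}}$, uniformly in $T$. Let $T\to\infty$ along a sequence for which $z_T$ converges.
\end{proof}

\subsection{The Fixed Point}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
\emph{Step 1. The data.} Let $U^\sharp$ be as in Definition \ref{def:data}. Put $f=\F(\chi U^\sharp)$ for $t<0$ and $f=0$ for $t\ge0$. The function $\F(\chi U^\sharp)$ is smooth in $t$ with values in $H^{s-1}$, and its time derivatives of order at most $s-1$ vanish at $t=0$. Hence $f$ is supported in $-1\le t\le0$, and
\[
\|f\|_{H^{s-1}_{-\delta}}\lesssim\mathcal E_s^0.
\]
We shall solve $\F(U)=f$ in $\mathfrak Y^s$.

\emph{Step 2. The nonlinear terms.} On a unit interval in $t\ge0$, we have $U=z\kk+V$, and by Lemma \ref{lm:N},
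\[
\N(U)=\int_0^1\N'(z\kk+yV)V\,dy,\qquad\N'(0)=0.
\]
Thus $\N(U)$ contains a decaying factor $V$ and a further small factor. On $[-1,0]$ the weight plays no role, and we use $\N(0)=0$ and $\N'(0)=0$. Let $\mathfrak B$ be the closed ball of small radius $\varrho$ in $\mathfrak Y^s$. Summing over unit intervals, we get for $U,\tilde U\in\mathfrak B$
\begin{equation}\label{eq:NL}
\begin{gathered}
{[q(U)]_{s-1}}\lesssim\varrho,\qquad\|\N(U)\|_{H^{s-1}_{-\delta}}\lesssim\varrho^2,\\
\|\N(U)-\N(\tilde U)\|_{H^{s-2}_{-\delta}}\lesssim\varrho\|U-\tilde U\|_{\mathfrak Y^{s-1}}.
\end{gathered}
\end{equation}
Also $\|q(U)-q(\tilde U)\|_{H^{s-2}(I\times S)}\lesssim\|U-\tilde U\|_{\mathfrak Y^{s-1}}$ for every unit interval $I$.

\emph{Step 3. Contraction.} For $U\in\mathfrak B$, let $\mathcal TU\in\mathfrak Y^s$ be the solution of
\[
\LL_{q(U)}\mathcal TU=f+\N(U)
\]
given by Proposition \ref{prop:lin} b). Its norm is at most $C_1(\mathcal E_s^0+\varrho^2)$. If $\varrho=2C_1\mathcal E_s^0$ and $\varepsilon_0$ is small, $\mathcal T$ maps $\mathfrak B$ into itself. With $j^*$ the first component of $\mathcal T\tilde U$,
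\[
\LL_{q(U)}(\mathcal TU-\mathcal T\tilde U)=\N(U)-\N(\tilde U)+\bigl((q(U)-q(\tilde U))\Delta_Sj^*,0\bigr).
\]
Here $\|\Delta_Sj^*\|_{H^{s-2}_{-\delta}}\lesssim\varrho$. Since $s-1\ge9$, Proposition \ref{prop:lin} b) and \eqref{eq:NL} give
\[
\|\mathcal TU-\mathcal T\tilde U\|_{\mathfrak Y^{s-1}}\lesssim\varrho\|U-\tilde U\|_{\mathfrak Y^{s-1}}.
\]
By weak compactness, $\mathfrak B$ is complete in this norm. So $\mathcal T$ has a fixed point $U$. It solves $\F(U)=f$ by \eqref{eq:split}, and it satisfies \eqref{eq:main}.

\emph{Step 4. Uniqueness and the initial values.} Let $\tilde U\in\X^{10}([t_0,t_1])$ solve $\F(\tilde U)=f$, with the same values of $(j,j_t,\tau)$ as $U$ at $t_0$. The functions $\mathcal D\tilde U$ and $\Delta_S\tilde j$ are continuous. At $t_0$ they agree with those of $U$, because the equation determines $w\tau_t$. They are therefore $O(\varrho)$ on some interval $[t_0,T]$.

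Extend $W=U-\tilde U$ by zero to $t<t_0$. It has the regularity required in Proposition \ref{prop:basic}, and for $t_0<t<T$,
\[
\LL_{q(U)}W=\N(U)-\N(\tilde U)+\bigl((q(U)-q(\tilde U))\Delta_S\tilde j,0\bigr).
\]
That proposition and \eqref{eq:Nlow} give $\|W\|_{\X^1_{\gamma_0}}\lesssim\varrho\|W\|_{\X^1_{\gamma_0}}$ on $(-\infty,T)$. Hence $W=0$ there, and by continuation $\tilde U=U$ on $[t_0,t_1]$.

Applied to $\tilde U=\chi U^\sharp$ on $[-1,0]$, this shows that $U$ takes the prescribed data at $t=0$. Applied with $t_0=0$, it proves the uniqueness of classical solutions.
\end{proof}

\section{Instability for $c_\nu\ge3K$}\label{sec:inst}

\begin{lm}\label{lm:growing}
If $n>3$, there is a real positive eigenvalue.
\end{lm}

\begin{proof}
Fix $\beta$ and $\Lambda$, and regard $n$ as a variable. By Lemma \ref{lm:ops}, the operator $\mathbb P^{-1}\Lh(\lambda)$ differs from the identity by a trace class operator on $(H^0)^2$. Let $D(\lambda,n)$ be its Fredholm determinant; see \cite[Chapter 3]{Si}. It is continuous, it is real for real $\lambda$, and it vanishes exactly at the eigenvalues. Since $\Lh=\mathbb M(1-\mathbb M^{-1}\Phi_0\pi)$, multiplicativity and \eqref{eq:zeta} give
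\[
D(\lambda,n)=\det\bigl(\mathbb P^{-1}\mathbb M(0)\bigr)\,c_*\beta\Bigl(1-\frac n3\Bigr)\lambda+O(\lambda^2).
\]
The first factor is nonzero and independent of $n$.

Let $n_0>3$. Then $D(\lambda,n_0)$ and $D(\lambda,1)$ have opposite signs for small $\lambda>0$. For large $\lambda$ they have the same sign, because $D(\lambda,n)\ne0$ for all $n\in[1,n_0]$ by Lemma \ref{lm:gap}. By Proposition \ref{prop:modes}, $D(\cdot,1)$ has no positive zero. So $D(\cdot,n_0)$ has one.
\end{proof}

To pass to the nonlinear problem we use an approximate solution of high order, following the idea of Grenier \cite{Gr}.

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
Let $n>3$. By Lemmas \ref{lm:gap} and \ref{lm:growing}, there is a largest real eigenvalue $\lambda_*>0$. Let $U_1$ be a real eigenfunction. Its first component is nonzero, since otherwise Lemma \ref{lm:res} would give $U_1=0$. Fix $\gamma\ge\max(\gamma_0,2\lambda_*)$ and an integer $N$ with $(N+1)\lambda_*>\gamma$. We seek
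\[
U^a=\sum_{k=1}^Ne^{k\lambda_*t}U_k.
\]
Then $\F(U^a)$ is a smooth function of $y=e^{\lambda_*t}$ near $y=0$. Its $k$th Taylor coefficient is $\Lh(k\lambda_*)U_k$ plus a smooth function determined by $U_1,\dots,U_{k-1}$. For $k\ge2$ the operator $\Lh(k\lambda_*)$ is invertible. We can thus choose smooth $U_k$ so that $\F(U^a)$ and all its derivatives are $O(e^{(N+1)\lambda_*t})$.

The equation $\F(U^a+W)=0$ is equivalent to
\[
\LL_{q(U^a+W)}W=-\F(U^a)+\N(U^a+W)-\N(U^a)+\bigl((q(U^a+W)-q(U^a))\Delta_Sj^a,0\bigr).
\]
Let $W$ lie in the unit ball of $\X^s_\gamma$ on $(-\infty,T)$. As $T\to-\infty$, the norms of $U^a$ and $W$ on unit intervals tend to zero uniformly. So does $\|\F(U^a)\|_{H^{s-1}_\gamma}$. By Lemma \ref{lm:N}, the right side is $o(1)$ in $H^{s-1}_\gamma$, and its Lipschitz constant from $\X^{s-1}_\gamma$ to $H^{s-2}_\gamma$ is $o(1)$. We now repeat Step 3 of the previous proof with Proposition \ref{prop:lin} a). For very negative $T$, this gives a solution $W$ in the unit ball. Since $\gamma\ge2\lambda_*$, the first part follows.

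Let $n=3$. Take $\eta=1+vt$, $J=\eta^3$ and $\Theta=\eta^{-1}$. Then $\Pi=\eta^{-4}$, $L_\eta\Theta^4=h^3$ and $r_{tt}=0$. The square bracket in \eqref{eq:lag} is $(3\eta^{-1})_t+3\eta^{-2}\eta_t=0$. So both equations hold, which is the second part.

It remains to prove the last assertion. For $n=3$, we have $\mathcal E_s^0=O(|v|)$, while $j_t=3v/(1+vt)$ is unbounded if $v<0$. For $n>3$, apply the first part with $2s+4$ in place of $s$, and fix $t_1$ with $c_0:=\|j_t(t_1)\|>0$. By the trace theorem, the values of this solution at time $t_0$ are compatible data of order $s$, and $\mathcal E_s^0\to0$ as $t_0\to-\infty$.
\end{proof}

\end{document}
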